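\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}

\newcommand{\bbN}{\mathbb N}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbC}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\title{Free groups and the spectra of simple C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct continuum many simple, separable, exact C*-algebras whose spectra are pairwise incomparable under Borel reducibility, and a class of simple C*-algebras in which the Borel spectrum is a complete invariant for stable isomorphism. A crossed product of the CCR algebra of a graph gives a spectrum that does not embed into the spectrum of any exact algebra.
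\end{abstract}

\maketitle

By a theorem of Kishimoto, Ozawa and Sakai \cite{KOS}, any two pure states of a simple separable C*-algebra differ by an automorphism. Farah \cite{Fa:Graphs} used the CCR algebras of graphs to show that separability is needed here, even for nuclear algebras. In the separable case no single irreducible representation stands out, and one wants to know what all of them together say about the algebra.

Let $P(A)$ be the pure state space of a separable C*-algebra $A$, and write $\phi\sim\psi$ if the GNS representations of $\phi$ and $\psi$ are unitarily equivalent. The \emph{spectrum} of $A$ is $\hat A=P(A)/{\sim}$. Dixmier asked whether the Mackey Borel structures on the spectra of all simple, separable, non-type I algebras are isomorphic (see \cite{Fa:Mackey, Lu}). By Glimm \cite{Gl} each of these spectra contains that of the CAR algebra, and by Elliott \cite{El} the answer is positive for nuclear algebras.

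Call a map from $\hat A$ to $\hat B$ \emph{Borel} if it lifts to a Borel map from $P(A)$ to $P(B)$. We write $\hat A\leq \hat B$ if there is a Borel injection, and call two spectra \emph{isomorphic} if there is a bijection that is Borel in both directions. Lupini \cite{Lu} has recently found a simple exact algebra whose spectrum is not isomorphic to that of the CAR algebra. He also showed that if no lifting is required, then Dixmier's question is independent of ZFC. As far as I know, it has remained open whether there is a third isomorphism type.

\begin{theorem}\label{T.many}
For every nonempty set $S$ of odd primes there is a simple, separable, unital, exact C*-algebra $A_S$ with a unique trace, such that $\hat A_S\leq \hat A_T$ implies $S\subseteq T$.
\end{theorem}

An almost disjoint family of sets of primes gives the following.

\begin{coro}
The spectra of simple separable C*-algebras have exactly $2^{\aleph_0}$ isomorphism types, and $2^{\aleph_0}$ of these are pairwise incomparable. \qed
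\end{coro}

The spectrum can even determine the algebra, to the largest extent possible.

\begin{theorem}\label{T.complete}
Let $K$ and $K'$ be compact $p$-adic Lie groups (the two primes may differ). Let $F\subseteq K$ and $F'\subseteq K'$ be dense nonabelian free subgroups of finite rank whose left translation actions are strongly ergodic. For the simple algebras $A=C(K)\rtimes_r F$ and $A'=C(K')\rtimes_r F'$ the following are equivalent.
\begin{enumerate}
\item The spectra of $A$ and $A'$ are isomorphic.
\item $\hat A\leq \hat A'$ and $\hat A'\leq \hat A$.
\item There are open subgroups $K_0\subseteq K$ and $K_0'\subseteq K'$ and a continuous isomorphism between them that sends $F\cap K_0$ onto $F'\cap K_0'$.
\item $A$ and $A'$ are stably isomorphic.
\end{enumerate}
\end{theorem}

A problem recorded by Farah asks whether spectra become more complicated on passing from nuclear to exact, and from exact to arbitrary, C*-algebras (see \cite{Lu}). Lupini's example settles the first step. The next theorem settles the second.

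\begin{theorem}\label{T.exact}
There is a simple, separable, unital C*-algebra $A$ such that $\hat A\not\leq\hat B$ for every separable exact C*-algebra $B$.
\end{theorem}

The method has a by-product that does not mention Borel structures.

\begin{theorem}\label{T.bidual}
If a nonabelian free group $F$ of finite rank acts on a unital nuclear C*-algebra $D$, then $(D\rtimes_r F)^{**}$ is the direct sum of the von Neumann crossed product $D^{**}\bar\rtimes F$ and an injective von Neumann algebra. In particular, up to quasi-equivalence the regular representation is the only factor representation of $C^*_r(F)$ that generates a non-injective factor.
\end{theorem}

Theorems \ref{T.many} and \ref{T.complete} are proved in \S\ref{S1}. The main step is Theorem~\ref{T.dichotomy}, which shows that a strongly ergodic equivalence relation can enter the spectrum of $D\rtimes_r F$ only through induced representations. Theorems \ref{T.exact} and \ref{T.bidual} are proved in \S\ref{S2}.

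All C*-algebras and their inclusions are unital. This costs nothing in Theorem~\ref{T.exact}, since $B$ can be replaced by its unitization. For a functional $\phi$ and a unitary $u$ we write $\phi^u(a)=\phi(u^*au)$. By Kadison's transitivity theorem, pure states satisfy $\phi\sim\psi$ if and only if $\psi=\phi^u$ for some $u$, and on a separable algebra this relation is Borel. Composition of maps is written as juxtaposition, and `ucp' stands for `unital completely positive'. Our general references are \cite{BO} and \cite{Ke}.

\section{Free groups and spectra}\label{S1}

Let $F$ be a nonabelian free group of finite rank, with word length $|g|$ and boundary $\partial F$. Suppose $F$ acts on a C*-algebra $D$, which for now need not be separable. We shall use three crossed products,
\[
A=D\rtimes_r F,\qquad C=(D\otimes C(\partial F))\rtimes_r F,\qquad M=D^{**}\bar\rtimes F.
\]
The action on $\partial F$ is amenable. Hence $C$ is also the full crossed product, and it is nuclear if $D$ is (\cite[\S 4.3 and \S 5.1]{BO}). The algebra $A$ is contained in $C$ and is weakly dense in $M$. Denote the canonical unitaries by $u_g$, and the canonical conditional expectations of $A$ onto $D$ and of $M$ onto $D^{**}$ by $E$.

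Let $z$ be the central projection of $A^{**}$ for which $zA^{**}=M$. A functional on $A$ is \emph{regular} if it extends to a normal functional on $M$. The regular functionals form a norm-closed subspace of $A^*$, which we identify with $M_*$. A state $\phi$ is \emph{singular} if $\phi(z)=0$, that is, if it dominates no nonzero regular positive functional. Every pure state is either regular or singular, and both properties are invariant under $\sim$.

For $t>0$ the formula $m_t(du_g)=e^{-t|g|}du_g$ defines a ucp map on $A$, because $e^{-t|g|}$ is positive definite (\cite{Ha:MAP}). These maps converge to the identity pointwise in norm as $t\to 0$.

\begin{lemma}\label{L.multiplier}
Let $\phi\in A^*$ and let $u\in A$ be a unitary.
\begin{enumerate}
\item $\phi m_t$ is regular for every $t>0$.
\item $\phi$ is regular if and only if $\lim_{t\to0}\|\phi m_t-\phi\|=0$.
\item $\lim_{t\to 0}\|\phi^u m_t-(\phi m_t)^u\|=0$.
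\end{enumerate}
\end{lemma}

\begin{proof}
For $\theta\in D^*$ and $g\in F$ the functional $\theta_g(a)=\theta(E(au_g^*))$ is regular. These functionals separate the points of $M$, so their span is norm-dense in~$M_*$.

(1) On a tree, the characteristic function of the set of pairs at distance $k$ is a Schur multiplier of completely bounded norm at most $2k+1$ (\cite[\S 12.3]{BO}). Apply it to $A$, viewed as an algebra of operator matrices indexed by $F$. We see that the projection $Q_k$ of $A$ onto $\sum_{|g|=k}Du_g$ has norm at most $2k+1$. Hence $m_t=\sum_k e^{-tk}Q_k$, with convergence in norm. Each $\phi Q_k$ is a finite sum of functionals of the form $\theta_g$, and (1) follows.

(2) One direction follows from (1), and the other from $\theta_gm_t=e^{-t|g|}\theta_g$ by density.

(3) Let $m_t(a)=V^*\sigma(a)V$ be a Stinespring dilation. Then
\[
\|\sigma(u)V-Vu\|^2=\|2-u^*m_t(u)-m_t(u)^*u\|\leq 2\|m_t(u)-u\|.
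\]
Therefore $\|m_t(u^*au)-u^*m_t(a)u\|\leq 2\|\sigma(u)V-Vu\|\,\|a\|$ tends to zero uniformly on the unit ball of $A$.
\end{proof}

Let $(M,H,J,H^+)$ be the standard form of $M$. We need the following facts from \cite{Ha:Standard}. Every positive $\omega\in M_*$ is given by a unique vector $\xi(\omega)\in H^+$, and
\begin{equation}\label{Eq.standard}
\|\xi(\omega)-\xi(\omega')\|^2\leq\|\omega-\omega'\|,\qquad \xi(\omega^u)=uJuJ\,\xi(\omega).
\end{equation}
For every automorphism $\beta$ of $M$ there is a unitary $W$ such that $\beta(a)=WaW^*$ and $\xi(\omega\beta)=W^*\xi(\omega)$.

The vectors $\xi(\theta E)$, for positive $\theta\in D^*$, span a closed subspace $H_1$, which is a copy of the standard Hilbert space of $D^{**}$. We have $H=\bigoplus_{g\in F}u_gH_1$. The projections $p_g$ onto $u_gH_1$ commute with $D$ and satisfy
\begin{equation}\label{Eq.p}
u_gp_hu_g^*=p_{gh},\qquad Jp_gJ=p_{g^{-1}}.
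\end{equation}
This is the usual description of the standard form of a crossed product (\cite{Ha:Dual}).

\begin{lemma}\label{L.extension}
To every singular state $\phi$ of $A$ one can assign a state $\tilde\phi$ of $C$ that extends it, so that the following hold.
\begin{enumerate}
\item $\|\tilde\phi-\tilde\psi\|\leq 2\|\phi-\psi\|^{1/2}$.
\item $\widetilde{\phi^u}=(\tilde\phi)^u$ for every unitary $u\in A$.
\item $\widetilde{\phi\beta}=\tilde\phi\beta$ for every automorphism $\beta$ of $D$ that commutes with the action of $F$. Here $\beta$ is extended so as to fix $C(\partial F)$ and all $u_g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a nonprincipal ultrafilter $\cU$ on $\bbN$, and let $\cB(H)$ act diagonally on the Hilbert space ultrapower $H^{\cU}$. Put
\[
H_\infty=\{\zeta\in H^{\cU}: p_g\zeta=0\text{ for all }g\in F\}.
\]
Identify $f\in\ell_\infty(F)$ with $\sum_g f(g)p_g\in\cB(H)$. The algebras $\ell_\infty(F)$, $D$ and $JDJ$ commute with all $p_h$, and the unitaries $u_g$ and $Ju_gJ$ permute these projections. So all of them preserve $H_\infty$, and $c_0(F)$ annihilates it. Since $C(\partial F)=C(F\cup\partial F)/c_0(F)$, we obtain a covariant representation of $D\otimes C(\partial F)$ on $H_\infty$. This gives a representation of $C$ on $H_\infty$ that extends the representation of $A$.

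By \eqref{Eq.p}, conjugation by $Ju_gJ$ sends $f$ to the function $h\mapsto f(hg)$. If $f\in C(F\cup\partial F)$, then this function differs from $f$ by an element of $c_0(F)$. Consequently
\begin{equation}\label{Eq.commute}
\text{$C$ and $JAJ$ commute on $H_\infty$.}
\end{equation}

For a state $\phi$ of $A$, Lemma~\ref{L.multiplier}(1) lets us define a unit vector
\[
\zeta_\phi=\bigl(\xi(\phi m_{1/n})\bigr)_{n}\in H^{\cU}.
\]
It satisfies $\langle a\zeta_\phi,\zeta_\phi\rangle=\phi(a)$ for $a\in A$.

We claim that $\zeta_\phi\in H_\infty$ if $\phi$ is singular. Let $\eta=p_g\zeta_\phi$. Then $\langle du_h\eta,\eta\rangle=0$ for all $d\in D$ and $h\neq 1$. So the functional that $\eta$ defines on $A$ factors through $E$, and it is regular. Extend the representation of $A$ on $H^{\cU}$ to a normal representation of $A^{**}$. Then $z\eta=\eta$ and $z\zeta_\phi=0$. Hence $\|\eta\|^2=\langle\zeta_\phi,\eta\rangle=0$, as claimed.

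Define $\tilde\phi(c)=\langle c\zeta_\phi,\zeta_\phi\rangle$ for $c\in C$. By \eqref{Eq.standard} we have $\|\zeta_\phi-\zeta_\psi\|^2\leq\|\phi-\psi\|$, and this gives (1). By \eqref{Eq.standard} and Lemma~\ref{L.multiplier}(3) we have $\zeta_{\phi^u}=uJuJ\zeta_\phi$, so (2) follows from \eqref{Eq.commute}.

For (3), extend $\beta$ to $M$ and let $W$ be the associated unitary. Since $\beta$ commutes with $E$ and fixes $u_g$, the unitary $W$ preserves $H_1$ and commutes with $u_g$. It therefore commutes with every $p_g$, and it implements $\beta$ on the image of $C$ in $\cB(H_\infty)$. Finally, $\beta$ commutes with $m_t$, and so $\zeta_{\phi\beta}=W^*\zeta_\phi$.
\end{proof}

From now on $\Gamma$ is a countable group acting on a standard probability space $(X,\mu)$ by measure-preserving transformations. The action is \emph{strongly ergodic} if every asymptotically invariant sequence of Borel sets $Y_n$ satisfies $\mu(Y_n)\mu(X\setminus Y_n)\to0$. Equivalently, for every $\e>0$ there are a finite $\Sigma\subseteq\Gamma$ and $L<\infty$ such that all Borel sets $Y\subseteq X$ satisfy
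\begin{equation}\label{Eq.strong}
\mu(Y)\mu(X\setminus Y)\leq \e+L\sum_{\gamma\in\Sigma}\mu(Y\triangle\gamma^{-1}Y).
\end{equation}
Every action with spectral gap has this property.

\begin{definition}
A \emph{field} of states of a separable C*-algebra $B$ is a weak*-Borel map $x\mapsto\phi_x$ on $X$. It is \emph{coherent} if for all $\gamma\in\Gamma$ and $\e>0$ there is a Borel map $u$ from $X$ into a finite set of unitaries of $B$ such that
\[
\int\|\phi_{\gamma x}-\phi_x^{u(x)}\|\,d\mu(x)<\e.
\]
A field of pure states is \emph{invariant} if $\phi_{\gamma x}\sim\phi_x$ for all $\gamma$ and almost all $x$. It is \emph{trivial} if almost all $\phi_x$ lie in one $\sim$-class.
\end{definition}

Every invariant field is coherent. Indeed, if $(v_j)$ is a dense sequence of unitaries, then $\min_{j\leq n}\|\phi_{\gamma x}-\phi_x^{v_j}\|$ decreases to zero almost everywhere.

The assignment in Lemma~\ref{L.extension} depends on an ultrafilter, so applying it to each member of a field need not give a field. We apply it to the whole field at once instead.

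\begin{lemma}\label{L.lift}
Assume $D$ is separable. For every invariant field $(\phi_x)$ of singular pure states of $A$ there is a coherent field $(\psi_x)$ of states of $C$ such that $\psi_x$ extends $\phi_x$ for almost all $x$.
\end{lemma}

\begin{proof}
Let $B$ be separable, and let $\omega$ be a positive functional on the C*-tensor product $L^\infty(X)\otimes B$ whose restriction to $L^\infty(X)$ is normal. By the Radon--Nikodym theorem, $\omega(f\otimes b)=\int f(x)\omega_x(b)\,d\mu$ for an essentially unique Borel family of positive functionals $\omega_x$. Testing on simple functions shows that $\|\omega-\omega'\|=\int\|\omega_x-\omega'_x\|\,d\mu$.

Replace $D$ by $L^\infty(X)\otimes D$, with $F$ acting trivially on the first factor. This replaces $A$ and $C$ by $L^\infty(X)\otimes A$ and $L^\infty(X)\otimes C$. Let $\omega$ be the state of $L^\infty(X)\otimes A$ given by $(\phi_x)$.

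We check that $\omega$ is singular. Suppose $0\leq\omega'\leq\omega$ and $\omega'$ is regular. Since the states $\phi_x$ are pure, $\omega'_x=h(x)\phi_x$ for some function $h$. By Lemma~\ref{L.multiplier}(2),
\[
\int h(x)\|\phi_xm_{1/n}-\phi_x\|\,d\mu\to0.
\]
By Fatou's lemma and Lemma~\ref{L.multiplier}(1), $\phi_x$ is regular for almost every $x$ with $h(x)>0$. Hence $\omega'=0$.

Let $(\psi_x)$ be the field that corresponds to the extension $\tilde\omega$ given by Lemma~\ref{L.extension}. Fix $\gamma$ and $\e$. Let $\beta$ be the automorphism $f\otimes d\mapsto (f\circ\gamma^{-1})\otimes d$. Then $\omega\beta$ and $\tilde\omega\beta$ correspond to $(\phi_{\gamma x})$ and $(\psi_{\gamma x})$. Since $(\phi_x)$ is coherent, there is a unitary $u\in L^\infty(X)\otimes A$ with finitely many values such that $\|\omega\beta-\omega^u\|<\e^2/4$. The three clauses of Lemma~\ref{L.extension} give $\|\tilde\omega\beta-\tilde\omega^u\|<\e$, as required.
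\end{proof}

The next three lemmas concern arbitrary nuclear algebras.

\begin{lemma}\label{L.Poincare}
Assume the action on $X$ is strongly ergodic and $N$ is separable and nuclear. There are a finite $\Sigma\subseteq\Gamma$ and $\delta>0$ with the following property. If a field $(\chi_x)$ of states of $N$ satisfies $\int\|\chi_{\gamma x}-\chi_x\|\,d\mu<\delta$ for all $\gamma\in\Sigma$, then
\[
\iint\|\chi_x-\chi_y\|\,d\mu(x)\,d\mu(y)\leq 1.
\]
\end{lemma}

\begin{proof}
Take $\Sigma$ and $L$ as in \eqref{Eq.strong} for $\e=1/(8\pi)$, and choose $\delta$ so that $2\pi L|\Sigma|\sqrt\delta\leq1/2$.

First let $N=M_n(\bbC)$. The square root $\xi_x$ of the density matrix of $\chi_x$ is a unit vector in the real Hilbert space of self-adjoint matrices. Let $\angle(x,y)$ be the angle between $\xi_x$ and $\xi_y$. By the Powers--St\o rmer inequality,
\[
\tfrac12\|\chi_x-\chi_y\|\leq\angle(x,y)\leq\tfrac\pi2\|\chi_x-\chi_y\|^{1/2}.
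\]
A uniformly random hyperplane through the origin separates $\xi_x$ from $\xi_y$ with probability $\angle(x,y)/\pi$. Apply \eqref{Eq.strong} to the sets $\{x:\langle\xi_x,v\rangle>0\}$ and average over all unit vectors $v$. This gives
\[
\iint\angle(x,y)\,d\mu\,d\mu\leq 2\pi\e+2L\sum_{\gamma\in\Sigma}\int\angle(x,\gamma x)\,d\mu.
\]
Hence $\iint\|\chi_x-\chi_y\|\leq 4\pi\e+2\pi L|\Sigma|\sqrt\delta\leq1$.

In general there are ucp maps $\kappa_j\colon N\to M_{n(j)}(\bbC)$ and $\lambda_j\colon M_{n(j)}(\bbC)\to N$ such that $\lambda_j\kappa_j$ converges pointwise to the identity. The first case applies to each field $(\chi_x\lambda_j)$. Since $\|\chi_x-\chi_y\|\leq\liminf_j\|(\chi_x-\chi_y)\lambda_j\|$, Fatou's lemma completes the proof.
\end{proof}

\begin{lemma}[Haagerup]\label{L.diagonal}
Let $U$ be a finite set of unitaries in a nuclear algebra $N$, and let $\e>0$. There are $a_1,\dots,a_n\in N$ with $\sum_i a_ia_i^*=1$ such that the map $\Theta(b)=\sum_i a_iba_i^*$ satisfies
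\[
\|u^*\Theta(b)u-\Theta(b)\|\leq\e\|b\|
\]
for all $u\in U$ and all $b$ in any C*-algebra containing $N$.
\end{lemma}

\begin{proof}
By \cite[Theorem 3.1]{Ha:Amenable}, $N$ has a virtual diagonal in the weak*-closed convex hull of $\{a\otimes a^*:\|a\|\leq1\}$. By the Hahn--Banach theorem there is a finite sum $d=\sum a_i\otimes a_i^*$ in this convex hull such that $s=\sum a_ia_i^*\leq 1$ is within $\e/3$ of $1$, and $\|\sum u^*a_i\otimes a_i^*u-d\|<\e/3$ in the projective norm for all $u\in U$. Add $(1-s)^{1/2}$ to the list of the $a_i$.
\end{proof}

\begin{lemma}\label{L.nuclear}
Assume the action on $X$ is strongly ergodic, $N$ is separable and nuclear, and $B\subseteq N$. Let $(\psi_x)$ be a coherent field of states of $N$ whose restrictions $\phi_x$ to $B$ form an invariant field of pure states. Then $(\phi_x)$ is trivial. In particular, every invariant field of pure states of $N$ is trivial.
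\end{lemma}

\begin{proof}
Take $\Sigma$ and $\delta$ from Lemma~\ref{L.Poincare}. Let $U$ be a finite set of unitaries that witnesses coherence for all $\gamma\in\Sigma$ with $\e=\delta/2$. Let $\Theta$ be given by Lemma~\ref{L.diagonal} for $U$ and $\delta/2$. Then $\|\psi^u\Theta-\psi\Theta\|\leq\delta/2$ for every state $\psi$ and $u\in U$. So Lemma~\ref{L.Poincare} applies to $\chi_x=\psi_x\Theta$, and we can fix $x$ such that
\[
Y=\{y:\|\chi_x-\chi_y\|<2\}
\]
has positive measure.

Let $\sigma_y$ be the GNS representation of $\psi_y$, with cyclic vector $\Omega_y$. The state $\chi_y$ is normal in $\sigma_y$. If $y\in Y$, then $\sigma_x$ and $\sigma_y$ are therefore not disjoint. Choose a nonzero projection $q\in\sigma_y(N)'$ such that $q\sigma_y$ is equivalent to a subrepresentation of $\sigma_x$. The vector $q\Omega_y$ is nonzero and defines a functional dominated by $\psi_y$. By purity, the restriction of this functional to $B$ is a nonzero multiple of $\phi_y$. Hence the restriction of $\sigma_x$ to $B$ contains the GNS representation of $\phi_y$.

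A representation on a separable Hilbert space has only countably many inequivalent irreducible subrepresentations. So the states $\phi_y$ lie in a single class on a set of positive measure. By ergodicity this set is conull.
\end{proof}

\begin{thm}\label{T.dichotomy}
Assume $D$ is separable and nuclear and the action of $\Gamma$ on $X$ is strongly ergodic. If $(\phi_x)$ is an invariant field of pure states of $D\rtimes_rF$, then either the field is trivial or almost every $\phi_x$ is regular.
\end{thm}

\begin{proof}
The set of $x$ for which $\phi_x$ is regular is Borel by Lemma~\ref{L.multiplier}, and it is invariant modulo null sets. If it is not conull, then almost every $\phi_x$ is singular. In that case apply Lemma~\ref{L.lift}, and then Lemma~\ref{L.nuclear} with $B=A$ and $N=C$.
\end{proof}

Suppose a countable group $\Lambda$ acts on a compact metrizable space $Y$. The \emph{point state} of $C(Y)\rtimes_r\Lambda$ at $y\in Y$ is $\omega_y(a)=E(a)(y)$. If $y$ has trivial stabilizer, then the GNS representation $\pi_y$ acts on $\ell_2(\Lambda y)$, and $C(Y)$ generates the diagonal masa. Hence $\omega_y$ is pure, and two such states are equivalent exactly when the points lie in the same orbit.

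\begin{lemma}\label{L.points}
If $F$ acts freely on $Y$, then every regular pure state $\phi$ of $C(Y)\rtimes_rF$ is equivalent to a point state.
\end{lemma}

\begin{proof}
The direct sum of the representations induced from the cyclic representations of $C(Y)$ extends to a faithful normal representation of $M$. The GNS representation of $\phi$ is irreducible and normal on $M$, so it is contained in one of the summands. This summand has the form $\int^\oplus\pi_y\,d\nu(y)$ for a probability measure $\nu$. Thus $\phi(a)=\int\langle\pi_y(a)\eta_y,\eta_y\rangle\,d\nu$ for some vectors $\eta_y$. By purity, the integral over any Borel subset of $Y$ is a multiple of $\phi$. By separability, $\langle\pi_y(\cdot)\eta_y,\eta_y\rangle=\|\eta_y\|^2\phi$ for almost all $y$. Any such $y$ with $\eta_y\neq0$ satisfies $\phi\sim\omega_y$.
\end{proof}

The following is a special case of Ioana's rigidity theorem for profinite actions \cite{Io}. We give the short argument for this case. Compact groups carry their normalized Haar measure.

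\begin{lemma}[Ioana]\label{L.Ioana}
Let $F$ and $F'$ be countable subgroups of metrizable profinite groups $K$ and $K'$. Assume $F$ is torsion-free and acts strongly ergodically on $K$ by left translations. Let $\theta\colon K\to K'$ be a Borel map such that
\begin{equation}\label{Eq.reduction}
Fx=Fy\iff F'\theta(x)=F'\theta(y)
\end{equation}
for all $x,y$ in a conull Borel set $Z$. Then there are an open subgroup $K_0\subseteq K$ and an injective continuous homomorphism $\rho\colon K_0\to K'$ such that $\rho^{-1}(F')=F\cap K_0$.
\end{lemma}

\begin{proof}
For $g\in F$ and $k\in K$ put
\[
w_g(x)=\theta(gx)\theta(x)^{-1},\qquad r_k(x)=\theta(x)^{-1}\theta(xk).
\]
We have $r_k(gx)=r_k(x)$ whenever $w_g(xk)=w_g(x)$. Almost everywhere, $w_g$ takes values in the countable set $F'$. So the measure of the set of such $x$ tends to $1$ as $k\to1$. By \eqref{Eq.strong} there is an open subgroup $K_1$ such that for $k\in K_1$ the distribution of $r_k$ gives no Borel set a measure in $[0.1,0.9]$. This distribution then has an atom $\rho_1(k)$ of mass greater than $0.9$. The identity $r_{kl}(x)=r_k(x)r_l(xk)$ shows that $\rho_1\colon K_1\to K'$ is a homomorphism. Its graph is Borel, and hence it is continuous.

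By Fubini's theorem there is $x_0\in K$ such that, with $y_0=\theta(x_0)$, the set
\[
R=\{k\in K_1: x_0k\in Z\text{ and }\theta(x_0k)=y_0\rho_1(k)\}
\]
has more than half the measure of $K_1$. Every $h\in K_1$ is therefore of the form $kl^{-1}$ with $k,l\in R$. Applying \eqref{Eq.reduction} to $x_0k$ and $x_0l$ gives
\[
x_0hx_0^{-1}\in F\iff y_0\rho_1(h)y_0^{-1}\in F'.
\]
Let $K_0=x_0K_1x_0^{-1}$ and $\rho(x_0hx_0^{-1})=y_0\rho_1(h)y_0^{-1}$. The kernel of $\rho$ is a compact subgroup of $K$ contained in $F$. It is countable, hence finite, and hence trivial.
\end{proof}

If $F$ is a dense subgroup of a compact metrizable group $K$, then its action on $K$ is free, minimal and uniquely ergodic. So $C(K)\rtimes_rF$ is simple (\cite{AS}) and has a unique trace. It is exact because it is contained in the nuclear algebra $C$.

\begin{lemma}\label{L.rigidity}
Let $F$ and $F'$ be nonabelian free groups of finite rank, dense in metrizable profinite groups $K$ and $K'$. Assume the action of $F$ on $K$ is strongly ergodic. Let $A=C(K)\rtimes_rF$ and $A'=C(K')\rtimes_rF'$. If $\hat A\leq\hat A'$, then there are $K_0$ and $\rho$ as in Lemma~\ref{L.Ioana}.
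\end{lemma}

\begin{proof}
Let $f\colon P(A)\to P(A')$ be a Borel lifting of an injection, and put $\phi_x=f(\omega_x)$ for $x\in K$. Then $\phi_x\sim\phi_y$ if and only if $Fx=Fy$. This field is invariant, and it is not trivial because orbits are null. By Theorem~\ref{T.dichotomy} and Lemma~\ref{L.points}, almost every $\phi_x$ is equivalent to a point state. The set $\{(x,y)\in K\times K':\phi_x\sim\omega_y\}$ is Borel and has countable sections. The Lusin--Novikov theorem gives a Borel map $\theta$ with $\phi_x\sim\omega_{\theta(x)}$ almost everywhere. This map satisfies \eqref{Eq.reduction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.many}]
The matrices
\[
\begin{pmatrix}1&2\\0&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&0\\2&1\end{pmatrix}
\]
freely generate a subgroup $F$ of finite index in $\SL_2(\bbZ)$. For odd $n$ they generate $\SL_2(\bbZ/n\bbZ)$, and by Selberg's theorem the resulting Cayley graphs form a family of expanders (see \cite[\S 4.4]{Lub}). Therefore the diagonal copy of $F$ in
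\[
K_S=\prod_{p\in S}\SL_2(\bbZ_p)
\]
is dense and acts with spectral gap. Let $A_S=C(K_S)\rtimes_rF$.

Suppose $\hat A_S\leq\hat A_T$ and $p\in S\setminus T$. By Lemma~\ref{L.rigidity}, an open subgroup of $K_S$ embeds continuously into $K_T$. This subgroup contains a principal congruence subgroup $\Delta$ of $\SL_2(\bbZ_p)$, which is a nonabelian pro-$p$ group.

Let $q\in T$. The kernel of the reduction map $\SL_2(\bbZ_q)\to\SL_2(\bbZ/q\bbZ)$ is a pro-$q$ group. So the image of $\Delta$ in $\SL_2(\bbZ_q)$ is isomorphic to a $p$-subgroup of $\SL_2(\bbZ/q\bbZ)$. The latter group has order $q(q-1)(q+1)$ and has cyclic subgroups of orders $q-1$ and $q+1$. Since $p$ is odd and $p\neq q$, its Sylow $p$-subgroups are cyclic. Thus the image of $\Delta$ in every factor of $K_T$ is abelian. Then $\Delta$ is abelian, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.complete}]
Clearly (1) implies (2).

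Assume (2). By Lemma~\ref{L.rigidity}, each of $K$ and $K'$ has an open subgroup that is isomorphic to a closed subgroup of the other. Both groups are infinite, and a compact $p$-adic Lie group has an open pro-$p$ subgroup. So the two primes agree, and $K$ and $K'$ have the same dimension. A closed subgroup of full dimension is open (see \cite{DDMS} for these facts). Hence the homomorphism $\rho$ of Lemma~\ref{L.rigidity} has open range, and (3) holds.

Assume (3). The corner of $A$ determined by the characteristic function of $K_0$ is $C(K_0)\rtimes_r(F\cap K_0)$. It is isomorphic to the corresponding corner of $A'$. Both corners are full by simplicity, and (4) follows.

If (4) holds, then $A$ and $A'$ are full corners of the same algebra $B=M_n(A)$. So it is enough to compare $B$ with a full corner $eBe$. Send $\phi\in P(eBe)$ to $\phi(e\cdot e)$. Send $\psi\in P(B)$ to the restriction of $\psi(b^*\cdot b)/\psi(b^*eb)$ to $eBe$, where $b$ is the first term of a fixed dense sequence in $B$ with $\psi(b^*eb)>0$. These maps are Borel, and they induce the usual mutually inverse bijections between the spectra. This proves (1).
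\end{proof}

\section{More on spectra and representations}\label{S2}

The distinction between the algebras $A_S$ survives tensoring with any nuclear algebra. In particular it is not detected by K-theory or traces.

\begin{corollary}
If $N$ is separable and nuclear and $\hat A_S\leq\widehat{A_T\otimes N}$, then $S\subseteq T$. Hence there are continuum many simple, separable, exact, $\cO_2$-absorbing C*-algebras with pairwise incomparable spectra.
\end{corollary}

\begin{proof}
Let $D=C(K_T)\otimes N$. A cyclic representation of $D$ is a direct integral of irreducible ones. Each of these induces an irreducible representation $\pi_y\otimes\sigma$ of $A_T\otimes N$. As in Lemma~\ref{L.points}, every regular pure state is therefore equivalent to some $\omega_y\otimes\psi$ with $\psi\in P(N)$.

Define $(\phi_x)_{x\in K_S}$ as in Lemma~\ref{L.rigidity}. By Theorem~\ref{T.dichotomy} and the Jankov--von Neumann theorem, there are Borel maps $\theta$ and $x\mapsto\psi_x$ with $\phi_x\sim\omega_{\theta(x)}\otimes\psi_x$ almost everywhere. The field $(\psi_x)$ is invariant, so it is trivial by Lemma~\ref{L.nuclear}. Thus $\theta$ satisfies \eqref{Eq.reduction}, and $S\subseteq T$ follows as in the proof of Theorem~\ref{T.many}. For the last assertion take $N=\cO_2$ and note that $\hat A_S\leq\widehat{A_S\otimes N}$.
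\end{proof}

We turn to Theorem~\ref{T.exact}. By Osajda's theorem \cite{Os} there is a group $\Gamma$ with a finite symmetric generating set $\Sigma$ whose Cayley graph contains a sequence of regular expander graphs $Z_m$ with $|Z_m|\to\infty$. We take the edges of the Cayley graph to be the pairs $(\gamma,s\gamma)$ with $s\in\Sigma$. The expansion property says that there is $c<\infty$ such that, for all $m$, every Hilbert space valued function $\eta$ on $Z_m$ satisfies
\begin{equation}\label{Eq.expander}
\avg_{v,w\in Z_m}\|\eta_v-\eta_w\|^2\leq c\avg_{(v,w)\text{ edge of }Z_m}\|\eta_v-\eta_w\|^2.
\end{equation}

\begin{lemma}\label{L.exact}
Assume this group $\Gamma$ has a mixing action on $(X,\mu)$, and $B$ is separable and exact. Then every invariant field $(\phi_x)$ of pure states of $B$ is trivial.
\end{lemma}

\begin{proof}
Suppose not. By ergodicity, $\phi_x\not\sim\phi_y$ for almost all pairs $(x,y)$. For states $\phi$ and $\psi$ put $\tp(\phi,\psi)=1-\frac14\|\phi-\psi\|^2$. This function is weak* upper semicontinuous and vanishes on pairs of inequivalent pure states. It equals $|\langle\xi,\xi'\rangle|^2$ if the two states are given by unit vectors $\xi,\xi'$ in one irreducible representation.

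Since the action is mixing, the distribution of $(\phi_x,\phi_{\gamma x})$ converges weakly to the product distribution as $\gamma\to\infty$. Hence $\int\tp(\phi_x,\phi_{\gamma x})\,d\mu\to0$. It follows that
\[
r_m(x)=\avg_{v,w\in Z_m}\tp(\phi_{vx},\phi_{wx})\qquad\text{satisfies}\qquad\int r_m\,d\mu\to0.
\]

Fix $0<\e<1/c$. By coherence for the elements of $\Sigma$, there is a finite set $U$ of unitaries of $B$ such that for all $m$
\[
e_m(x)=\avg_{(v,w)\text{ edge of }Z_m}\ \min_{u\in U}\|\phi_{wx}-\phi_{vx}^u\|\qquad\text{satisfies}\qquad\int e_m\,d\mu<\e.
\]
By Kirchberg's theorem \cite{KP} we may assume $B\subseteq\cO_2$. Take $a_1,\dots,a_n\in\cO_2$ as in Lemma~\ref{L.diagonal} for $U$ and $\e$.

Fix $m$, and fix $x$ such that $\phi_{\gamma x}\sim\phi_x$ for all $\gamma$. Choose a representation of $\cO_2$ whose restriction to $B$ contains the GNS representation of $\phi_x$. For $v\in Z_m$ the state $\phi_{vx}$ is given by a unit vector in this irreducible subspace. Let $q_v$ be the projection onto that vector, and put $h_v=\sum_i a_i^*q_va_i$. Then $h_v$ is positive, has trace $1$, and has rank at most $n$.

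By irreducibility $\|q_w-uq_vu^*\|_1=\|\phi_{wx}-\phi_{vx}^u\|$. By duality, Lemma~\ref{L.diagonal} gives $\|\sum_ia_i^*uq_vu^*a_i-h_v\|_1\leq\e$ for $u\in U$. So the average of $\|h_v-h_w\|_1$ over the edges is at most $e_m(x)+\e$. Apply \eqref{Eq.expander} to the Hilbert--Schmidt operators $h_v^{1/2}$ and use the Powers--St\o rmer inequality to obtain
\[
2-2\avg_{v,w}\Tr(h_v^{1/2}h_w^{1/2})\leq c(e_m(x)+\e).
\]
The bound on the rank gives $\Tr(h_v^{1/2}h_w^{1/2})\leq(n\Tr(h_vh_w))^{1/2}$, and therefore
\[
\avg_{v,w}\Tr(h_v^{1/2}h_w^{1/2})\leq n^{1/2}\bigl\|\avg_v h_v\bigr\|_2\leq n^{3/2}\bigl\|\avg_v q_v\bigr\|_2=n^{3/2}r_m(x)^{1/2}.
\]
We have shown that $2\leq c(e_m(x)+\e)+2n^{3/2}r_m(x)^{1/2}$ for all $m$ and almost all $x$. Integrating and letting $m\to\infty$ gives $2\leq2c\e$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.exact}]
Let $\Gamma$ be as above. Let $G$ be the graph on $\Gamma\times\{0,1\}$ whose only edges join $(\gamma,0)$ to $(\gamma,1)$. Its CCR algebra $B(G)$, in the sense of \cite{Fa:Graphs}, is $\bigotimes_\Gamma M_2(\bbC)$. The group $\Gamma$ acts on $G$ by translations. Put
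\[
A=B(G)\rtimes_r\Gamma\cong C(2^\Gamma)\rtimes_r\Lambda,\qquad\text{where }\Lambda=\Bigl(\bigoplus_\Gamma\bbZ/2\bbZ\Bigr)\rtimes\Gamma.
\]
The action of $\Lambda$ on $2^\Gamma$ is minimal. The set $X$ of points with trivial stabilizer is conull for the uniform product measure, and in particular dense. So $A$ is simple by \cite{AS}.

The shift action of $\Gamma$ on $X$ is mixing. The point states $(\omega_x)_{x\in X}$ form an invariant field that meets each $\sim$-class in a countable set. If $\hat A\leq\hat B$, then the image of this field is a nontrivial invariant field of pure states of $B$. By Lemma~\ref{L.exact}, $B$ is not exact.
\end{proof}

Every separable unital C*-algebra is a quotient of the full group algebra $C^*(F_\infty)$. Hence the unitary dual of $F_\infty$ lies strictly above the spectrum of every separable exact algebra.

For Theorem~\ref{T.bidual} we need one more fact about standard forms. The \emph{self-polar form} of a state $\phi$ of a C*-algebra $A$ is
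\[
s_\phi(a,b)=\langle aJbJ\xi(\phi),\xi(\phi)\rangle,\qquad a,b\in A.
\]
It can be computed in the standard form of any central summand of $A^{**}$ that supports $\phi$. Call a positive semidefinite sesquilinear form $s$ on $A$ \emph{admissible for $\phi$} if $s(a,1)=\phi(a)$ for all $a$, and $s(a,b)\geq0$ whenever $a,b\geq0$. The form $s_\phi$ is admissible. Woronowicz's maximality theorem \cite{Wo} states that every admissible $s$ satisfies $s(a,a)\leq s_\phi(a,a)$ for all $a$.

\begin{proof}[Proof of Theorem~\ref{T.bidual}]
We use the notation of Lemma~\ref{L.extension} and its proof. The algebra $(1-z)A^{**}$ is a direct product of algebras $R=\pi_\phi(A)''$ with $\phi$ singular. So it is enough to show that each such $R$ is injective. Let
\[
s(a,b)=\langle aJbJ\zeta_\phi,\zeta_\phi\rangle=\lim_{n\to\cU}s_{\phi m_{1/n}}(a,b).
\]
This form is admissible for $\phi$, and so $s(a,a)\leq s_\phi(a,a)$. On the other hand, the form $s_\phi(m_t(a),m_t(b))$ is admissible for $\phi m_t$. Hence $s_\phi(m_t(a),m_t(a))\leq s_{\phi m_t}(a,a)$, and in the limit $s_\phi(a,a)\leq s(a,a)$. By polarization, $s=s_\phi$.

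Let $H_R$ be the standard Hilbert space of $R$, with conjugation $J_R$. The vectors $aJ_RbJ_R\xi(\phi)$, for $a,b\in A$, span a dense subspace of $H_R$. Since $s=s_\phi$, the formula
\[
V\bigl(aJ_RbJ_R\xi(\phi)\bigr)=aJbJ\zeta_\phi
\]
defines an isometry $V\colon H_R\to H_\infty$. It intertwines both the left and the right actions of $A$. By \eqref{Eq.commute}, the range of the ucp map $\Psi(c)=V^*cV$ on $C$ commutes with $J_R\pi_\phi(A)J_R$. So $\Psi$ maps $C$ into $R$, and it extends $\pi_\phi$.

Since $C$ is nuclear, $c\otimes y\mapsto\Psi(c)y$ defines a ucp map from the minimal tensor product $C\otimes R'$ into $\cB(H_R)$. By Arveson's theorem it extends to a ucp map $\Phi$ on $C\otimes\cB(H_R)$. The algebra $A\otimes1$ lies in the multiplicative domain of $\Phi$. Hence $y\mapsto\Phi(1\otimes y)$ takes values in $R'$, and it is a conditional expectation of $\cB(H_R)$ onto $R'$. Therefore $R'$ is injective, and so is $R=J_RR'J_R$.

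If $D=\bbC$, then $M$ is the free group factor, which is not injective. This gives the last assertion.
\end{proof}

\section{Concluding remarks}

Theorem~\ref{T.dichotomy} marks a limit of the Kishimoto--Ozawa--Sakai theorem among separable algebras. The algebra $A_S$ has singular pure states, for example the pure extensions of pure states of $C^*_r(F)$. By \cite{KOS}, any one point state can be moved to a singular state by an automorphism. Yet every automorphism of $A_S$, and even every Borel injection of $\hat A_S$ into itself, sends the class of almost every point state to the class of a point state.

Lupini asks in \cite{Lu} whether the spectrum of every simple, separable, exact, non-nuclear algebra lies strictly above that of the CAR algebra. The algebra $C^*_r(F)$ has no regular pure states, because a $\mathrm{II}_1$ factor has no minimal projections. By Theorem~\ref{T.dichotomy}, no strongly ergodic action gives a nontrivial invariant field in its spectrum. Together with Theorem~\ref{T.bidual}, this makes it a candidate for a counterexample. I could not decide the following.

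\begin{question}
Are the spectra of $C^*_r(F_2)$ and of the CAR algebra isomorphic?
\end{question}

The boundary argument in Lemma~\ref{L.extension} makes sense for any hyperbolic group. The positive definite multipliers of Lemma~\ref{L.multiplier}, however, do not exist for infinite groups with property~(T).

\begin{question}
Do Theorems \ref{T.bidual} and \ref{T.dichotomy} hold for all torsion-free nonelementary hyperbolic groups?
\end{question}

Several ideas used above come from elsewhere. The closest earlier work is \cite{Lu}, where point representations of a crossed product obstruct a reduction to the CAR spectrum. I claim no priority for the last sentence of Lemma~\ref{L.nuclear}. Averaging maps such as $\Theta$ are also the main tool of \cite{KOS}.

Composing a state with multipliers and passing to the positive cone of a standard form is a technique of Ozawa--Popa \cite{OP} and Popa--Vaes \cite{PV}. Theorem~\ref{T.dichotomy} can be read as a counterpart, for spectra, of their theorems on uniqueness of Cartan subalgebras. The commutation \eqref{Eq.commute} goes back to Akemann and Ostrand \cite{AO}. Extensions of representations of $C^*_r(F)$ to the boundary crossed product were studied by Kuhn and Steger \cite{KS}.

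The passage from orbit equivalence relations to profinite groups, and the choice of the groups $K_S$, are Ioana's \cite{Io}. Expanders were combined with square roots of trace class operators by Ozawa in \cite{Oz}.

\begin{thebibliography}{99}

\bibitem{AO}
C.~A. Akemann and P.~A. Ostrand, \emph{On a tensor product C*-algebra associated with the free group on two generators}, J. Math. Soc. Japan \textbf{27} (1975), 589--599.

\bibitem{AS}
R.~J. Archbold and J.~S. Spielberg, \emph{Topologically free actions and ideals in discrete C*-dynamical systems}, Proc. Edinburgh Math. Soc. \textbf{37} (1994), 119--124.

\bibitem{BO}
N.~P. Brown and N.~Ozawa, \emph{C*-algebras and finite-dimensional approximations}, Graduate Studies in Mathematics, vol.~88, Amer. Math. Soc., 2008.

\bibitem{DDMS}
J.~D. Dixon, M.~P.~F. du Sautoy, A.~Mann, and D.~Segal, \emph{Analytic pro-$p$ groups}, second ed., Cambridge University Press, 1999.

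\bibitem{El}
G.~A. Elliott, \emph{The Mackey--Borel structure on the spectrum of an approximately finite-dimensional separable C*-algebra}, Trans. Amer. Math. Soc. \textbf{233} (1977), 59--68.

\bibitem{Fa:Graphs}
I.~Farah, \emph{Graphs and CCR algebras}, Indiana Univ. Math. J. \textbf{59} (2010), 1041--1056.

\bibitem{Fa:Mackey}
I.~Farah, \emph{A dichotomy for the Mackey Borel structure}, Proceedings of the 11th Asian Logic Conference, World Scientific, 2012, pp.~86--93.

\bibitem{Gl}
J.~Glimm, \emph{Type I C*-algebras}, Ann. of Math. \textbf{73} (1961), 572--612.

\bibitem{Ha:Standard}
U.~Haagerup, \emph{The standard form of von Neumann algebras}, Math. Scand. \textbf{37} (1975), 271--283.

\bibitem{Ha:Dual}
U.~Haagerup, \emph{On the dual weights for crossed products of von Neumann algebras I}, Math. Scand. \textbf{43} (1978), 99--118.

\bibitem{Ha:MAP}
U.~Haagerup, \emph{An example of a non nuclear C*-algebra, which has the metric approximation property}, Invent. Math. \textbf{50} (1979), 279--293.

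\bibitem{Ha:Amenable}
U.~Haagerup, \emph{All nuclear C*-algebras are amenable}, Invent. Math. \textbf{74} (1983), 305--319.

\bibitem{Io}
A.~Ioana, \emph{Orbit equivalence and Borel reducibility rigidity for profinite actions with spectral gap}, J. Eur. Math. Soc. \textbf{18} (2016), 2733--2784.

\bibitem{Ke}
A.~S. Kechris, \emph{Classical descriptive set theory}, Graduate Texts in Mathematics, vol.~156, Springer, 1995.

\bibitem{KP}
E.~Kirchberg and N.~C. Phillips, \emph{Embedding of exact C*-algebras in the Cuntz algebra $\mathcal O_2$}, J. Reine Angew. Math. \textbf{525} (2000), 17--53.

\bibitem{KOS}
A.~Kishimoto, N.~Ozawa, and S.~Sakai, \emph{Homogeneity of the pure state space of a separable C*-algebra}, Canad. Math. Bull. \textbf{46} (2003), 365--372.

\bibitem{KS}
M.~G. Kuhn and T.~Steger, \emph{Monotony of certain free group representations}, J. Funct. Anal. \textbf{179} (2001), 1--17.

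\bibitem{Lub}
A.~Lubotzky, \emph{Discrete groups, expanding graphs and invariant measures}, Progress in Mathematics, vol.~125, Birkh\"auser, 1994.

\bibitem{Lu}
M.~Lupini, \emph{Solution to Dixmier's Problem about spectra of C*-algebras}, preprint, arXiv:2609.26319, 2026.

\bibitem{Os}
D.~Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. \textbf{225} (2020), 159--191.

\bibitem{Oz}
N.~Ozawa, \emph{A note on non-amenability of $\mathcal B(\ell_p)$ for $p=1,2$}, Internat. J. Math. \textbf{15} (2004), 557--565.

\bibitem{OP}
N.~Ozawa and S.~Popa, \emph{On a class of $\mathrm{II}_1$ factors with at most one Cartan subalgebra}, Ann. of Math. \textbf{172} (2010), 713--749.

\bibitem{PV}
S.~Popa and S.~Vaes, \emph{Unique Cartan decomposition for $\mathrm{II}_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. \textbf{694} (2014), 215--239.

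\bibitem{Wo}
S.~L. Woronowicz, \emph{Selfpolar forms and their applications to the C*-algebra theory}, Rep. Math. Phys. \textbf{6} (1974), 487--495.

\end{thebibliography}
\end{document}
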